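\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}\newcommand{\CO}{\mathcal O}\newcommand{\ST}{\mathscr T}
\newcommand{\fg}{\mathfrak g}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fh}{\mathfrak h}\newcommand{\fu}{\mathfrak u}
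\newcommand{\sG}{\mathsf G}\newcommand{\sL}{\mathsf L}\newcommand{\sV}{\mathsf V}
\newcommand{\sP}{\mathsf P}\newcommand{\sU}{\mathsf U}
\newcommand{\sX}{\mathsf X}\newcommand{\sY}{\mathsf Y}
\newcommand{\sg}{\mathsf g}\newcommand{\ssl}{\mathsf l}\newcommand{\sn}{\mathsf n}
\newcommand{\sa}{\mathsf a}\newcommand{\ssb}{\mathsf b}
\newcommand{\ve}{\varepsilon}\newcommand{\Si}{\Sigma}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Deep level Hecke algebras depend only on the residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group and $p$ an odd prime not dividing the order of its Weyl group. We show that the Hecke algebra of $G$ over a local field of residue characteristic $p$, together with the idempotents of all congruence subgroups, depends only on the residue field. The coefficients may be any $\overline\BZ[1/p]$-algebra. In particular, $G(\BQ_p)$ and $G(\BF_p(\!(t)\!))$ have isomorphic Hecke algebras at every level, whereas Kazhdan's theorem needs the two fields to be closer and closer as the level grows. It follows that the modular representation theory, the multiplicities of Moy--Prasad types, the unitary dual and the Plancherel measure depend only on the residue field.
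\end{abstract}
\maketitle

\section{Introduction}

In \cite{IN} Ivanov and Nie computed the cohomology of deep level Deligne--Lusztig varieties for elliptic tori, allowing coefficients of any characteristic other than $p$. For suitable Borel subgroups the weight spaces are induced from Yu-type subgroups, and the inducing complex is the tensor product of a Heisenberg-type representation with the cohomology of a classical Deligne--Lusztig variety. The varieties are defined through a deep truncation of the ring of integers, and these truncations are very different for $\BQ_p$ and $\BF_p(\!(t)\!)$. The answer, however, is assembled from characters and from objects over the residue field. In this article we show that the entire smooth representation theory of a split group behaves in this way, in all depths at once.

Let $G$ be a split connected reductive group over $\BZ$, with split maximal torus $T$, Weyl group $W$ and apartment $\CA=X_*(T)\otimes\BR$. Let $k$ and $k'$ be \emph{any} two non-archimedean local fields with the same residue field $\BF_q$, of characteristic $p$. We assume throughout that
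\[ p\nmid 2|W|. \]
Put $\Lambda=\overline\BZ[1/p]\subseteq\BC$. Let $\CH$ and $\CH'$ be the Hecke algebras of compactly supported locally constant $\Lambda$-valued measures on $G(k)$ and $G(k')$. For $x\in\CA$ and $r>0$ we have the Moy--Prasad subgroups $G_{x,r}\subseteq G(k)$ and $G'_{x,r}\subseteq G(k')$. For $x=0$ and $r=m\in\BZ_{\ge1}$ they are the principal congruence subgroups of level $m$. We write $e_K$ for the idempotent of an open pro-$p$ subgroup $K$.

The two fields are called \emph{$l$-close} if $\CO_k/\varpi^l\cong\CO_{k'}/\varpi'^l$. Kazhdan \cite{Kaz} proved that for each $m$ there is an $l\ge m$ such that the Hecke algebras of level $m$ are isomorphic for $l$-close fields. This is the standard tool for moving representations between characteristic $0$ and characteristic $p$. A field which is $l$-close to $\BF_q(\!(t)\!)$ has absolute ramification index at least $l$, so the method never compares representations of positive depth over $\BQ_p$ and $\BF_p(\!(t)\!)$. Our main result removes the closeness assumption.

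\begin{theorem}\label{thm:hecke}
Let $x\in\CA$. There is an isomorphism of $\Lambda$-algebras $\iota\colon\CH\to\CH'$ such that
\[ \iota(e_{G_{x,r}})=e_{G'_{x,r}}\qquad\text{for all } r>0. \]
In particular, for every commutative $\Lambda$-algebra $R$ and every $r>0$,
\[ \CH_R(G(k),G_{x,r})\cong\CH_R(G(k'),G'_{x,r}). \]
Over $\BC$ there is such an isomorphism which also preserves the involution $f^*(g)=\overline{f(g^{-1})}$ and the trace $f\mapsto f(1)$, where $G(\CO_k)$ and $G(\CO_{k'})$ have volume $1$.
\end{theorem}

For varying $x$ these isomorphisms come from a single equivalence of categories. Once uniformizers are chosen, the groups $G_{x,s}/G_{x,s+}$ and $G'_{x,s}/G'_{x,s+}$ are identified, compatibly with the action of the common reductive quotient $\sG_x(\BF_q)$ of the two parahorics. For a set $\Omega$ of characters of this group and a smooth representation $V$, let $V^\Omega\subseteq V^{G_{x,s+}}$ be the sum of the corresponding eigenspaces. Call $V$ \emph{cuspidal} if all functions $g\mapsto e_Kgv$ have compact support modulo the center. Over a field this is the usual notion \cite[II.2.7]{Vig}.

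\begin{theorem}\label{thm:equiv}
For every commutative $\Lambda$-algebra $R$ there is an $R$-linear equivalence of categories of smooth representations
\[ \Psi\colon\Rep_RG(k)\longrightarrow\Rep_RG(k'), \]
compatible with extension of scalars, with the following properties.
\begin{enumerate}
\item For all $x\in\CA$, $s>0$ and all $\sG_x(\BF_q)$-stable sets $\Omega$ there is an isomorphism $V^\Omega\cong\Psi(V)^\Omega$, functorial in $V$. In particular, $V^{G_{x,s}}\cong\Psi(V)^{G'_{x,s}}$.
\item $V$ is cuspidal if and only if $\Psi(V)$ is.
\item $\Psi$ commutes with compact induction from the Yu-type subgroups of \S\ref{sec:yu}, in the sense of \eqref{eq:cind}.
\end{enumerate}
\end{theorem}

We give two applications, one to modular representations and one to harmonic analysis.

\begin{corollary}\label{cor:mod}
Over any algebraically closed field of characteristic $\ne p$ there is a bijection between the irreducible smooth representations of $G(k)$ and $G(k')$ which preserves depth, cuspidality, $\mathrm{Ext}$-groups, the dimensions of all Moy--Prasad fixed spaces, and the multiplicities of all characters of the groups $G_{x,s}/G_{x,s+}$, $s>0$. The bijections for $\overline\BQ_\ell$ and $\overline\BF_\ell$ commute with reduction modulo $\ell$.
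\end{corollary}

\begin{corollary}\label{cor:cstar}
The full group $C^*$-algebras of $G(k)$ and $G(k')$ are isomorphic, and so are the reduced ones. The bijection of Corollary \ref{cor:mod} for $\BC$ restricts to a homeomorphism of unitary duals which preserves the Plancherel measure. For semisimple $G$ it preserves discrete series and their formal degrees.
\end{corollary}

\begin{remark}
(1) Some condition on $p$ is necessary. The blocks of $\Rep_\BC\mathrm{SL}_2(k)$ which are not module categories of commutative rings correspond to the characters of $\CO_k^\times$ of order at most $2$. There are four for $\BQ_2$ and infinitely many for $\BF_2(\!(t)\!)$.

(2) Unlike Kazhdan's isomorphism, $\iota$ depends on choices and does not come from a bijection of double cosets. This is unavoidable already for $G=\mathbb G_m$, since $(\BZ/p^3)^\times$ has elements of order $p^2$ and $(\BF_p[t]/t^3)^\times$ has none. The same example shows that Theorem \ref{thm:hecke} fails with coefficients in $\overline\BF_p$.

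(3) We do not treat non-split groups, and we do not prove that $\Psi$ is compatible with parabolic induction or with Langlands parameters.
\end{remark}

\subsection*{Earlier work}
Kazhdan's theorem has been extended to all reductive groups and to Iwahori congruence subgroups \cite{Gan1,Gan2}, to other coefficient rings \cite{Dhar}, and to Bernstein blocks \cite{Mis}. All these results assume that the fields are close. For arbitrary fields, Karemaker \cite{Kar} showed that the complex Hecke algebras of $\mathrm{GL}_2$ over any two $p$-adic fields are Morita equivalent. She asked whether they are isomorphic, and what happens for other groups \cite[\S5.1]{Kar}. Theorem \ref{thm:hecke} answers both questions when the residue fields agree and $p\nmid2|W|$.

The closest general results are the reductions to depth zero, by Bushnell--Kutzko \cite{BK} for $\mathrm{GL}_n$, by Adler--Fintzen--Mishra--Ohara \cite{AFMO} for complex Bernstein blocks, and by Dat--Fintzen \cite{DF} for blocks over $\Lambda$. They describe each block up to equivalence, and so make a bare equivalence of categories plausible. But the Hecke algebra of level $m$ is the endomorphism ring of one particular projective object, $\ind_{G_{0,m}}^{G(k)}1$, and an abstract equivalence of blocks does not locate this object. Locating it is the main step here.

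\subsection*{Method}
In \S\ref{sec:data} we build a tree of data inside the finite Lie algebra of $G$ and lift it to both fields. Each datum gives Yu-type subgroups, and in \S\ref{sec:yu} we show that the algebra linking their idempotents is the same for $k$ and $k'$. In \S\ref{sec:dec} we write $\ind_{G_{x,r}}^{G(k)}1$ as a direct sum of representations induced from these subgroups, by a recursion which takes place entirely over $\BF_q$ (Theorem \ref{thm:dec}). The recursion divides multiplicities by powers of $q$. We need an isomorphism of modules, not an identity in a Grothendieck group, so each division has to be exact. This is ensured by keeping track of the $p$-parts of orbit sizes.

Several ingredients are adapted from earlier work. Good elements and their conjugation properties go back to Adler \cite{Adl} and Kim--Murnaghan \cite{KM}. The groups and the intertwining argument of \S\ref{sec:yu} are Yu's \cite{Yu}, and the identity \eqref{eq:convex} is modelled on Meyer--Solleveld \cite{MS}. That Yu-type idempotents exhaust and decompose the category is known \cite{Kim,Fin,DF}, though it also follows from our arguments. Lowering the depth of a nilpotent coset is the ``descent and recovery'' of Moy--Prasad \cite{MP} and DeBacker \cite{DeB}, and multiplicities of degenerate types were studied by Tsai \cite{Tsai}. The results of \cite{IN} motivated this article but are not used in the proofs.

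\section{Notation and setup}

\subsection{General notation}
A prime always marks an object attached to $k'$. Everything stated for $k$ holds for $k'$ too. Sans serif letters denote objects over $\BF_q$. We write ${}^gX=gXg^{-1}$, and $\ind$ is compact induction. ``Near'' means ``in a neighbourhood which is small enough for both fields''.

Fix a uniformizer $\varpi$ of $k$, and normalize the valuation on $\overline k$ by $\ord\varpi=1$. Fix a non-trivial character $\psi\colon\BF_q\to\Lambda^\times$. We inflate it to $\CO_k$ and extend it to a character $\psi$ of $k$.

The ring $\Lambda$ is a B\'ezout domain containing $1/p$ and all roots of unity. Hence the group ring of a finite $p$-group is a product of matrix algebras over $\Lambda$. In particular, smooth representations of pro-$p$ groups on finite free $\Lambda$-modules are determined by their characters and decompose as they do over $\BC$.

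\subsection{Filtrations}
Fix a closed embedding $G\subseteq\mathrm{GL}_N$ over $\BZ_{(p)}$ for which $T$ is diagonal and $\tr(XY)$ is a perfect form on $\operatorname{Lie}G$. To obtain one, take the direct sum of the following representations: $p$ copies of any closed embedding; a basis of the characters of $G$; and, for each simple factor of $G_{\rm ad}$, the standard representation in type $B$, the exterior square of the standard representation in type $C$, and the adjoint representation otherwise.

Let $\fg=\operatorname{Lie}G(k)$, and let $\CB\supseteq\CA$ be the extended building of $G(k)$. We view $\CA$ inside $\BR^N$. For $x\in\CA$ and a matrix $A$ over $k$ put
\[ v_x(A)=\min_{i,j}\,(\ord A_{ij}+x_i-x_j), \]
and extend this to $x\in\CB$ by $v_{gx}({}^gA)=v_x(A)$. For a finite tuple $\mathbf x$ of points, $v_{\mathbf x}$ is the minimum of the $v_x$ over its entries. For a subspace $\mathfrak v\subseteq\fg$ and a subgroup $L\subseteq G_k$ put
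\[ \mathfrak v_{\mathbf x,a}=\{X\in\mathfrak v: v_{\mathbf x}(X)\ge a\},\qquad L_{\mathbf x,a}=\{g\in L(k):v_{\mathbf x}(g-1)\ge a\}, \]
where $a>0$ in the second case. The index $a+$ means strict inequality. For $G$ and a single point these are the Moy--Prasad filtrations. We write $L_x$ for the stabilizer of $x$ in $L(k)$.

A \emph{twisted Levi subgroup} $L\subseteq G_k$ is a $k$-subgroup which becomes a Levi subgroup over $\overline k$. As $p\nmid|W|$, all maximal tori split over tame extensions, and by tame descent \cite{Pra} the extended building $\CB(L)$ is a subset of $\CB$. If $y\in\CB(L)$, then over a tame extension we can conjugate $y$ into $\CA$ and, at the same time, $L$ to a Levi subgroup containing $T$. We call this \emph{splitting} $(L,y)$. It shows that $\fg=\fl\oplus\fl^\perp$ is compatible with $v_y$. Hence the annihilator of $\fl_{y,a}$ in $\fl$ under $\psi(\tr XY)$ is $\fl_{y,-a+}$.

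We also use the following consequences of $p\nmid2|W|$, see \cite{St}. The stabilizer in a Weyl group of a vector in $X_*(T)\otimes\overline\BF_q$ is generated by reflections, and the roots vanishing on this vector form a Levi subsystem. Centralizers of semisimple Lie algebra elements are twisted Levi subgroups, over $k$ as well as over $\BF_q$. The prime $p$ is very good for all of them.

\subsection{Residues}
Let $x\in\CA$ and $v_x(A)\ge a$. Define a matrix $\res^a_x(A)$ over $\BF_q$ as follows. Its $(i,j)$ entry is the residue class of $\varpi^{x_i-x_j-a}A_{ij}$ if the exponent is an integer, and $0$ otherwise. If $g\in G(k)$ maps $x$ to $y\in\CA$, define $\res_{y,x}(g)$ in the same way from $\varpi^{y_i-x_j}g_{ij}$. Residues are multiplicative, and the kernel of $\res_{x,x}$ on $G_x$ is $G_{x,0+}$.

Put $\sG=G_{\BF_q}$ and $\sg=\operatorname{Lie}\sG(\BF_q)$. Let $\sg_{x,a}$ be the sum of the $T$-weight spaces of $\sg$ whose weight $\alpha$ satisfies $\alpha(x)\equiv a \bmod\BZ$. Then $\res_x^a$ identifies $\fg_{x,a}/\fg_{x,a+}$ with $\sg_{x,a}$. The $\sg_{x,a}$ are the weight spaces of the diagonalizable subgroup scheme $\mathsf D_x\subseteq T_{\BF_q}$ whose character group is the image of $x\colon X^*(T)\to\BR/\BZ$. The connected centralizer $\sG_x$ of $\mathsf D_x$ is generated by $T$ and the root groups with $\alpha(x)\in\BZ$.

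For $n$-tuples $\mathbf x,\mathbf y$ in $\CA$, let $\sG(\mathbf y,\mathbf x)$ be the set of $n$-tuples of residues of those $g\in G(k)$ which map $\mathbf x$ to $\mathbf y$.

\begin{lemma}\label{lm:Gres}
The set $\sG(\mathbf y,\mathbf x)$ lies in $\sG(\BF_q)^n$ and does not depend on $k$. Moreover, $\sG_x(\BF_q)\subseteq\sG(x,x)$.
\end{lemma}
\begin{proof}
By \cite[7.4.4, 7.4.9]{BT}, the elements $g$ in question are the products of an element of $N_G(T)(k)$ mapping $\mathbf x$ to $\mathbf y$ with elements of root subgroups fixing $\mathbf x$. Write the first factor as $\dot w\,\nu(\varpi)\,t$ with $\dot w\in N_G(T)(\BZ)$, $\nu\in X_*(T)$ and $t\in T(\CO_k)$. Its action on $\CA$ depends only on $\dot w$ and $\nu$, and its residue at any point is the reduction of $\dot wt$. The residue at $x$ of a root element $u_\alpha(c)$ is the reduction of $u_\alpha(c\varpi^{-\ord c})$ if $\ord c+\alpha(x)=0$, and is $1$ if $\ord c+\alpha(x)>0$. These descriptions do not involve $k$. The last claim holds because $\sG_x(\BF_q)$ is generated by $T(\BF_q)$ and root elements.
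\end{proof}

\subsection{A substitute for the exponential}\label{sec:exp}
Let $\lambda(g)$ be the orthogonal projection of $\frac12(g-g^{-1})$ to $\operatorname{Lie}G$. This is a variant of the quasi-logarithms of \cite{BR,KV}. The morphism $\lambda$ is equivariant and its differential at $1$ is the identity, so it has an equivariant formal inverse $\ve$ over $\BZ_{(p)}$. From $\ve(-X)=\ve(X)^{-1}$ we get
\[ \ve(X)=1+X+\tfrac12X^2+\cdots,\qquad X*Y:=\lambda(\ve(X)\ve(Y))=X+Y+\tfrac12[X,Y]+\cdots. \]
Choose coordinates which are weight vectors for $T$. In either series, each monomial occurring in a coordinate of weight $\alpha$ has its coefficient in $\BZ_{(p)}$, and it is a product of coordinates whose weights add up to $\alpha$. So the term of degree $n$ of $\ve(X)$ has $v_x\ge n\,v_x(X)$, and similarly for $X*Y$.

Thus $\ve$ converges to an equivariant bijection $\bigcup_{x\in\CB}\fg_{x,0+}\to\bigcup_{x\in\CB}G_{x,0+}$ with inverse $\lambda$. For $X\in\fg_{x,0+}$ and $a>0$ it maps $X+\fg_{x,a}$ onto $\ve(X)G_{x,a}$, so it carries Haar measure to Haar measure. By equivariance it maps $\fl_{x,a}$ onto $L_{x,a}$ for every twisted Levi subgroup $L$. If $\mathfrak a,\mathfrak b\subseteq\fg_{x,0+}$ are lattices and $\mathfrak a$, $\mathfrak b$, $\mathfrak a+\mathfrak b$ are closed under $*$, then comparing volumes gives
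\begin{equation}\label{eq:prod}
\ve(\mathfrak a+\mathfrak b)=\ve(\mathfrak a)\,\ve(\mathfrak b).
\end{equation}

\section{Residual data}\label{sec:data}

\subsection{Good elements}
Let $L$ be a twisted Levi subgroup and fix $r>0$. Call a matrix \emph{small} if all its eigenvalues have valuation $>-r$. Call $\gamma\in\fl$ \emph{good} (of depth $-r$) if it lies in the Lie algebra of a maximal torus of $L$, the least valuation of its eigenvalues is $-r$, and the value of each root of $L$ on $\gamma$ is $0$ or has valuation $-r$. We then write $M=Z_L(\gamma)$ and $\fn=\fl\cap\fm^\perp$. Two good elements are \emph{congruent} if they have the same centralizer and their difference is small.

Let $y\in\CB(M)$. By splitting $(M,y)$ we see that $v_y(\gamma)=-r$, that $\ad\gamma$ is a bijection of $\fn$ which lowers $v_y$ by exactly $r$, and that elements congruent to $\gamma$ lie in $\gamma+\fm_{y,-r+}$. If $y\in\CA$, we also see that $\res_y^{-r}\gamma$ is semisimple. On the other hand, the residue of a small element of $\fg_{y,-r}$ is nilpotent, by its characteristic polynomial.

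\begin{lemma}\label{lm:good}
\begin{enumerate}
\item Let $y\in\CB(L)$, and let $X\in\fl_{y,-r}$ be regular semisimple and not small. Let $M\supseteq Z_L(X)$ be the twisted Levi subgroup whose roots are those with $\ord d\alpha(X)>-r$. Then $y\in\CB(M)$, and there is a good $\gamma$ with centralizer $M$ such that $X-\gamma$ is small.
\item Let $\gamma$ be good, $\mathbf y$ a tuple in $\CB(M)$ and $a>0$. Every element of $\gamma+\fm_{\mathbf y,-r+}+\fn_{\mathbf y,-r+a}$ is $L_{\mathbf y,a}$-conjugate to an element of $\gamma+\fm_{\mathbf y,-r+}$.
\item Let $\gamma_1,\gamma_2$ be good. If $\gamma_1+X_1=\gamma_2+X_2$ with $X_i\in\fm_i$ small, then $\gamma_1$ and $\gamma_2$ are congruent. If they are moreover $L(k)$-conjugate, then they are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $E$ be a tame Galois splitting field of the torus $T_1=Z_L(X)$, and let $c\in E$ have valuation $r$. Then $cX\in X_*(T_1)\otimes\CO_E$. The Cartan matrix of $M$ is invertible over $\BZ_{(p)}$. So $X$ is uniquely the sum of an element $\gamma$ killed by the roots of $M$ and a combination of coroots of $M$, and this combination is small. Hence $\gamma$ is good with centralizer $M$.

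Choose a parabolic subgroup $MU$ of $L_E$. By the Iwasawa decomposition there is $u\in U(E)$ with $z=uy\in\CB(M,E)$. We have $v_z({}^uX)\ge-r$ and ${}^uX\in X+\fu$, so $v_z(X)\ge-r$. Thus $c\ad X$ does not lower $v_z$. Its eigenvalues on $\fu$ are units, so by Cayley--Hamilton its inverse on $\fu$ does not lower $v_z$ either.

Filter $U=U_1\supseteq U_2\supseteq\cdots$ by the weights of a central cocharacter of $M$ defining $U$. Suppose that $u\in U_i$, with image $Y$ in $U_i/U_{i+1}=\fu(i)$. The $\fu(i)$-component of ${}^uX$ is $[Y,X]$, hence $v_z(Y)\ge0$. Multiplying $u$ on the left by an element of $U_i(E)$ fixing $z$, we achieve $u\in U_{i+1}$. In the end $u=1$, so $y\in\CB(M,E)\cap\CB=\CB(M)$.

(2) Write the element as $\gamma+Y+Z$ with $Y\in\fm_{\mathbf y,-r+b}$ and $Z\in\fn_{\mathbf y,-r+a}$, where $0<b\le a$. Take $A\in\fn_{\mathbf y,a}$ with $[A,\gamma]=-Z$. Conjugation by $\ve(A)$ gives an element of $\gamma+Y+\fl_{\mathbf y,-r+a+b}$. Now iterate and pass to the limit.

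(3) The space $\fm_i$ is the sum of the generalized eigenspaces of $\ad(\gamma_i+X_i)$ on $\fl$ for the eigenvalues of valuation $>-r$. Hence $\fm_1=\fm_2$ and $M_1=M_2$. Then $X_1$ and $X_2$ commute, so $\gamma_1-\gamma_2$ is small. If $\gamma_1$ and $\gamma_2$ are conjugate, then $\gamma_2=w\gamma_1$ for some $w$ in the Weyl group of $L$ with respect to a maximal torus of $M_1$. Let $c$ have valuation $r$. Then $w$ fixes the reduction of $c\gamma_1$, so it is a product of reflections in roots vanishing on this reduction. These roots vanish on $\gamma_1$, because $\gamma_1$ is good. So $w\gamma_1=\gamma_1$.
\end{proof}

Combining (2) and (3), we get for $g\in L(k)$ and a tuple $\mathbf y$ in $\CB(M)$:
\begin{equation}\label{eq:hensel}
{}^g\gamma\in\gamma+\fl_{\mathbf y,-r+}\quad\Longrightarrow\quad g\in L_{\mathbf y,0+}\,M(k).
\end{equation}

\subsection{Data and their lifts}

\begin{definition}
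A \emph{datum} $\Si$ of length $d\ge0$ consists of real numbers $r_1>\dots>r_d>0$, commuting non-zero semisimple elements $\Gamma_1,\dots,\Gamma_d\in\sg$, a subtorus $S\subseteq T$, and a coset $\CA_\Si\subseteq\CA$ of $X_*(S)\otimes\BR$. We put $r_0=\infty$.

A \emph{lift} of $\Si$ to $k$ is a sequence of good elements $\gamma_i\in\fl^{i-1}$ of depth $-r_i$, where $L^0=G_k$ and $L^i=Z_{L^{i-1}}(\gamma_i)$, with the following two properties. The torus $S$ is a maximal split torus of $L:=L^d$ with apartment $\CA_\Si$. For all $i$ and all $y\in\CA_\Si$ we have $\res_y^{-r_i}\gamma_i=\Gamma_i$.
\end{definition}

The order of the groups is opposite to that in \cite{Yu}, and $L^i=L^{i-1}$ is allowed. Put $\fn^i=\fl^{i-1}\cap(\fl^i)^\perp$, so that $\fg=\fl\oplus\bigoplus_i\fn^i$.

Let $\Si$ be a datum which has a lift. The following objects do not involve $k$. Let $\ssl^i$ be the centralizer of $\Gamma_1,\dots,\Gamma_i$ in $\sg$, and put $\sn^i=[\Gamma_i,\ssl^{i-1}]$ and $\ssl=\ssl^d$. For $y\in\CA_\Si$ these spaces are graded, with pieces $\ssl_{y,a}=\ssl\cap\sg_{y,a}$ and so on. Let $\sL$ be the centralizer of all the $\Gamma_i$ in $\sG$. The group $\mathsf D_y$ scales each $\Gamma_i$, so it acts on $\sL$. The identity component $\sL_y$ of the fixed points is reductive, with Lie algebra $\ssl_{y,0}$, by \cite[A.8.10, A.8.12]{CGP}. It is also the identity component of $\sL\cap\sG_y$. Finally, for $n$-tuples in $\CA_\Si$ put
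\[ \sL(\mathbf y,\mathbf x)=\sG(\mathbf y,\mathbf x)\cap\sL(\BF_q)^n. \]
By Lemma \ref{lm:Gres} we have $\sL_y(\BF_q)\subseteq\sL(y,y)$.

\begin{lemma}\label{lm:Lres}
Fix a lift of $\Si$.
\begin{enumerate}
\item For $y\in\CA_\Si$, the map $\res_y^a$ sends $\fl_{y,a}$ onto $\ssl_{y,a}$ and $\fn^i_{y,a}$ onto $\sn^i_{y,a}$.
\item For tuples $\mathbf x,\mathbf y$ in $\CA_\Si$, the residues of the elements of $L(k)$ mapping $\mathbf x$ to $\mathbf y$ form the set $\sL(\mathbf y,\mathbf x)$.
\item For $y,w\in\CB(L)$ we have $L(k)\cap G_{y,0+}G_{w,0+}=L_{y,0+}L_{w,0+}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each part we pass from $L^{i-1}$ to $L^i$. For (1), note that $\ad\Gamma_i$ vanishes on the residues of $\fl^i$ and is bijective on those of $\fn^i$.

(2) The residues of elements of $L(k)$ commute with all $\Gamma_i$. Conversely, let $g\in L^{i-1}(k)$ map $\mathbf x$ to $\mathbf y$, with residues commuting with $\Gamma_i$. Then ${}^g\gamma_i\in\gamma_i+\fl^{i-1}_{\mathbf y,-r_i+}$. By \eqref{eq:hensel}, some element of $L^i(k)$ maps $\mathbf x$ to $\mathbf y$ and has the same residues.

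(3) Let $g_1\in L^{i-1}_{y,0+}$ and $g_2\in L^{i-1}_{w,0+}$ satisfy $g_1g_2\in L(k)$. Then ${}^{g_2}\gamma_i={}^{g_1^{-1}}\gamma_i$ lies in $\gamma_i+\fl^{i-1}_{(y,w),-r_i+}$. By \eqref{eq:hensel} there is $h\in L^{i-1}_{(y,w),0+}$ with $hg_2\in L^i(k)$. So $g_1g_2=(g_1h^{-1})(hg_2)\in L^i_{y,0+}L^i_{w,0+}$.
\end{proof}

\subsection{A tree of data}

\begin{proposition}\label{prop:tree}
There is a rooted tree $\ST$ whose vertices are data, each with a lift to $k$ and a lift to $k'$, such that the root has length $0$ and the following holds for each $\Si\in\ST$, of length $d$.
\begin{enumerate}
\item Each child $\tilde\Si$ of $\Si$ arises by appending one term $(r_{d+1},\Gamma_{d+1})$ to $\Si$ and one element to each lift. Moreover, $\CA_{\tilde\Si}\subseteq\CA_\Si$.
\item Let $y\in\CA_\Si$ and $0<r<r_d$, and let $0\ne\Gamma\in\ssl_{y,-r}$ be semisimple. Then there are a child $\tilde\Si$, a point $z\in\CA_{\tilde\Si}$ and $\sa\in\sL(z,y)$ with $r_{d+1}=r$ and $\Gamma_{d+1}={}^\sa\Gamma$.
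\item If two children have the same $r_{d+1}$, and their elements $\gamma_{d+1}$ are congruent up to $L(k)$-conjugacy, then they coincide. The same holds for $k'$.
\item $S$ is a maximal split torus of $\sL_y$ for every $y\in\CA_\Si$.
\end{enumerate}
\end{proposition}
\begin{proof}
Given $\Si$ and $0<r<r_d$, we construct the children with $r_{d+1}=r$. By a \emph{pair} we mean $(y,\Gamma)$ as in (2). A \emph{lift} of a pair is a good $\gamma\in\fl$ with $y\in\CB(M)$ and $\res_y^{-r}\gamma=\Gamma$. An element congruent to a lift is a lift. By Lemma \ref{lm:good}(2) and (3), any two lifts of a pair are congruent up to $L_{y,0+}$-conjugacy.

Let $S_\Gamma$ be the largest subtorus of $S$ fixing $\Gamma$. By density, $\Gamma$ is the residue of a regular semisimple element of $\fl_{y,-r}$ fixed by $S_\Gamma$. Apply Lemma \ref{lm:good}(1) to this element, in $L$ and in $Z_L(S_\Gamma)$. We obtain a good $\gamma$ fixed by $S_\Gamma$, with $y\in\CB(Z_M(S_\Gamma))$. Its residue is the semisimple part of $\Gamma$, so $\gamma$ is a lift. We call such a lift \emph{adapted}. It is a lift of $(z,\Gamma)$ for every $z$ in $\tilde\CA=y+X_*(S_\Gamma)\otimes\BR$.

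Call $(y,\Gamma)$ \emph{standard} if $\dim S_\Gamma$ is maximal among the $\sL(y,y)$-conjugates of $\Gamma$. We claim that this maximum is the split rank of $M$. It is at most the split rank, since every conjugate has an adapted lift, whose centralizer is conjugate to $M$. Conversely, let $S_1$ be a maximal split torus of $M$ whose apartment contains $y$. Then $y\in\CB(Z_L(S_1))$, so $y$ lies in the apartment of a maximal split torus of $L$ containing $S_1$. Some $l\in L_y$ conjugates that torus to $S$, and then the residue of ${}^l\gamma$ is fixed by ${}^lS_1\subseteq S$. This proves the claim. So for a standard pair with an adapted lift, $S_\Gamma$ is a maximal split torus of $M$ with apartment $\tilde\CA$, and all pairs $(z,\Gamma)$ with $z\in\tilde\CA$ are standard.

Define the \emph{class} of a standard pair to be
\[ \{(w,{}^\sa\Gamma):\ w\in\CA_\Si,\ z\in\tilde\CA,\ \sa\in\sL(w,z)\}. \]
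Neither standardness nor the class involves $k$, and every pair lies in some class. By Lemma \ref{lm:Lres}(2) and $\CB(M)=M(k)\tilde\CA$, the class consists of the pairs which have a lift $L(k)$-conjugate to $\gamma$. Hence the classes form a partition, and two pairs lie in the same class if and only if their lifts are congruent up to $L(k)$-conjugacy.

Choose one standard pair in each class, together with adapted lifts to $k$ and $k'$. Appending $(r,\Gamma)$ and replacing $(S,\CA_\Si)$ by $(S_\Gamma,\tilde\CA)$ gives the children. Properties (1)--(3) follow.

Property (4) holds for the root. Assume it for $\Si$, and let $z\in\tilde\CA$. A split torus of $\sL_z$ fixing $\Gamma$ is $\sL_z(\BF_q)$-conjugate to a subtorus of $S$. As $(z,\Gamma)$ is standard, its dimension is at most $\dim S_\Gamma$. This is (4) for the child.
\end{proof}

From now on all data belong to $\ST$.

\subsection{Jordan decomposition and nilpotent elements}
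Let $y\in\CA_\Si$, $s>0$ and $\sX\in\ssl_{y,-s}$. The semisimple and nilpotent parts of $\sX$ again lie in $\ssl_{y,-s}$. Indeed, if $\sX$ is not nilpotent, apply Lemma \ref{lm:good}(1) to a regular semisimple element with residue $\sX$.

For a cocharacter $\mu$ we denote its weight spaces by $\ssl(i)$, and sums of them by $\ssl(>i)$.

\begin{lemma}\label{lm:nilp}
Let $\sX\in\ssl_{y,-s}$ be nilpotent. After conjugating $\sX$ by $\sL_y(\BF_q)$, there is $\mu\in X_*(S)$ with the following properties, where $\sP\subseteq\sL_y$ is the parabolic subgroup of $\mu$ and $\sU$ its unipotent radical. The element $\sX$ has weight $2$. Its stabilizer in $\sL_y(\BF_q)$ lies in $\sP(\BF_q)$. Its $\sU(\BF_q)$-orbit is $\sX+\ssl_{y,-s}(>2)$.
\end{lemma}
\begin{proof}
For $\sX=0$ take $\mu=0$. Otherwise let $\mu_0$ be a cocharacter of $\sL$ over $\overline\BF_q$ associated with $\sX$, and let $\sP_0\subseteq\sL$ be its parabolic subgroup. We use the following facts, valid in very good characteristic \cite[\S5]{Jan}, \cite{Pre}. The element $\sX$ has weight $2$, and $[\ssl(i),\sX]=\ssl(i+2)$ for $i\ge0$. The centralizer of $\sX$ is smooth, lies in $\sP_0$, and permutes the associated cocharacters transitively. Consequently $\sP_0$, and the variety $\mathsf C$ of $\sP_0$-conjugates of $\mu_0$, depend only on the line through $\sX$. They are defined over $\BF_q$, and $\mathsf C$ is a torsor under the unipotent radical $\sU_0$ of $\sP_0$.

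The stabilizer of this line in the automorphism group scheme of $\sL$ is smooth, because its intersection with $\sL_{\rm ad}$ is an extension of $\mathbb G_m$ by a smooth centralizer. Its geometric points preserve $\sU_0$ and $\mathsf C$, so it acts on both. Hence so does $\mathsf D_y$, even if $\mathsf D_y$ is not smooth. The weight filtration of $\sU_0$ is $\mathsf D_y$-stable, and its quotients are vector groups with linear action. An affine-linear action of a diagonalizable group scheme on an affine space over $\BF_q$ has a rational fixed point. Going down the filtration, we find a rational $\mathsf D_y$-fixed point $\mu={}^u\mu_0$ of $\mathsf C$, with $u\in\sU_0$.

Thus $\mu$ is a rational cocharacter of $\sL_y$. By Proposition \ref{prop:tree}(4), after a conjugation we may assume that $\mu\in X_*(S)$. The component $\sX_2$ of $\sX$ of $\mu$-weight $2$ equals ${}^u\sX$, so $\mu$ is associated with $\sX_2$. Moreover $\sX_2\in\ssl_{y,-s}$ and $\sX\in\sX_2+\ssl_{y,-s}(>2)$. Taking graded pieces gives $[\ssl_{y,0}(i),\sX_2]=\ssl_{y,-s}(i+2)$ for $i\ge1$. By successive approximation, the $\sU(\BF_q)$-orbit of $\sX_2$ is $\sX_2+\ssl_{y,-s}(>2)$. So $\sX_2$ is a conjugate of $\sX$ with the required properties.
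\end{proof}

\section{Yu-type subgroups and their Hecke algebras}\label{sec:yu}

\subsection{Groups and characters}
For each element $\gamma_i$ in the tree we choose, once and for all, a character $\phi_i\colon L^i(k)\to\Lambda^\times$ of finite order such that
\[ \phi_i(\ve(X))=\psi(\tr\gamma_iX)\qquad\text{for }y\in\CB(L^i),\ X\in\fl^i_{y,r_i}. \]
Such a character exists. The linear form $\tr(\gamma_i\,\cdot\,)$ factors through the Lie algebra of the tame torus $L^i/L^i_{\rm der}$, and the isogeny from the connected center to this torus has degree prime to $p$. So the form defines a character of the graded piece of depth $r_i$ of the torus. Extend it to the group of $k$-points and pull it back. The characters $\phi_i$ and $\phi_i'$ are chosen independently of each other.

Fix $\Si\in\ST$ and put $\phi=\prod_i\phi_i|_{L(k)}$. For $X\in\fg$ let $X^i\in\fl^i$ and $X_i\in\fn^i$ be the orthogonal projections. For $y\in\CB(L)$, and for $0<s\le r_d$ or $s=0+$, put
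\[ \fh_{y,s}=\fl_{y,s}\oplus\bigoplus_i\fn^i_{y,r_i/2},\qquad \fh^+_{y,s}=\fl_{y,s}\oplus\bigoplus_i\fn^i_{y,r_i/2+}, \]
and let $H_{y,s}$, $H_{y,s}^+$ be their images under $\ve$. We abbreviate $H_y=H_{y,0+}$ and $K_y^+=H^+_{y,0+}$, and put $K_y=L_yH_y$. On the union of the sets $H_y$ define the function
\[ \theta(\ve(X))=\prod_i\phi_i(\ve(X^i)). \]
It is invariant under conjugation by $L(k)$, and it agrees with $\phi$ on $L_{y,0+}$. For $y\in\CA_\Si$ put
\[ \sV_y=\bigoplus_i\sn^i_{y,r_i/2},\qquad\omega(v,w)=\sum_i\tr(\Gamma_i[v_i,w_i]). \]
The form $\omega$ is non-degenerate, as $\ad\Gamma_i$ is bijective on $\sn^i$. For $h=\ve(X)\in H_y$ let $\bar h\in\sV_y$ be the sum of the residues of the $X_i$.

\begin{lemma}\label{lm:groups}
Let $y\in\CA_\Si$. For $X,Y\in\fh_{y,0+}$ and $1\le i\le d$ we have
\begin{align}
(X*Y)_i&\equiv X_i+Y_i &&\bmod\ \fn^i_{y,r_i/2+},\label{eq:bch1}\\
(X*Y)^i&\equiv X^i*Y^i+\tfrac12[X_i,Y_i]^i&&\bmod\ \fl^i_{y,r_i+}.\label{eq:bch2}
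\end{align}
Consequently $H_{y,s}$ is a group, $h\mapsto\bar h$ is a homomorphism from it onto $\sV_y$ with kernel $H^+_{y,s}$, and
\begin{equation}\label{eq:theta}
\theta(gh)=\theta(g)\,\theta(h)\,\psi\big(\tfrac12\omega(\bar g,\bar h)\big)\qquad(g,h\in H_y).
\end{equation}
\end{lemma}
\begin{proof}
Split $(L,y)$ and consider the non-linear monomials of $X*Y$, as in \S\ref{sec:exp}. Every factor of such a monomial contributes a positive amount to $v_y$. A factor from $(\fl^i)^\perp$ contributes at least $r_i/2$, and strictly more unless it is from $\fn^i$.

A monomial in an $\fn^i$-coordinate has at least one factor from $(\fl^i)^\perp$. This gives \eqref{eq:bch1}. A monomial in an $\fl^i$-coordinate has either no such factor or at least two. Those with none make up the non-linear part of $X^i*Y^i$. The others have $v_y>r_i$, except for the quadratic monomials in the $\fn^i$-coordinates. This gives \eqref{eq:bch2}. The assertions about $H_{y,s}$ follow from \eqref{eq:bch1} and the case $i=d$ of \eqref{eq:bch2}. Applying $\phi_i\circ\ve$ to \eqref{eq:bch2} gives \eqref{eq:theta}.
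\end{proof}

So $K_y$ is a group, and $\theta$ is a $K_y$-invariant character of $K_y^+$. Let $e_y=e_{\Si,y}\in\CH$ be its idempotent, so that $he_y=\theta(h)e_y$ for $h\in K_y^+$. For $v=\bar h\in\sV_y$, and for $\sa=\res_{z,y}(l)\in\sL(z,y)$ with $l\in L(k)$, put
\[ [v]=\theta(h)^{-1}h\,e_y\in e_y\CH e_y,\qquad[\sa]=\phi(l)^{-1}l\,e_y\in e_z\CH e_y. \]
These elements do not depend on the choice of $h$ and $l$. They satisfy
\begin{equation}\label{eq:rels}
[v][w]=\psi\big(\tfrac12\omega(v,w)\big)[v+w],\qquad[\sa][\ssb]=[\sa\ssb],\qquad[\sa][v]=[{}^\sa v][\sa].
\end{equation}
The algebra $\CK_y$ spanned by $K_ye_y$ has the basis $[v][\sa]$, where $v\in\sV_y$ and $\sa\in\sL(y,y)$. As \eqref{eq:rels} does not involve $k$, we obtain an isomorphism $\CK_y\to\CK_y'$, written $a\mapsto a'$.

\subsection{Intertwining}

\begin{proposition}\label{prop:int}
Let $\Si,\tilde\Si\in\ST$, $y\in\CA_\Si$, $z\in\CA_{\tilde\Si}$ and $g\in G(k)$. If $e_{\Si,y}\,g\,e_{\tilde\Si,z}\ne0$, then $\Si=\tilde\Si$ and $g\in H_yL(k)H_z$.
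\end{proposition}
\begin{proof}
We mark the objects attached to $\tilde\Si$ with a tilde. The hypothesis says that $\theta$ and ${}^g\tilde\theta$ agree on $K_y^+\cap{}^g\tilde K_z^+$, and it depends only on $H_yg\tilde H_z$. Suppose that the two data have a common ancestor of length $j$, that $g\in L^j(k)$, and that one of them has length $>j$. By induction it suffices to show that they have a common ancestor of length $j+1$ and that $g\in H_yL^{j+1}(k)\tilde H_z$.

By symmetry we may assume $r:=r_{j+1}\ge\tilde r_{j+1}$, where a missing depth counts as $0$. Put $\gamma=\gamma_{j+1}$. Put $\tilde\gamma=\tilde\gamma_{j+1}$ if $\tilde r_{j+1}=r$, and $\tilde\gamma=0$ otherwise. On $L^j(k)$ the first $j$ factors of $\theta$ and of ${}^g\tilde\theta$ are the same character, so we may cancel them. The remaining factors are given by $\psi(\tr\gamma X)$ on $\fl^j_{y,r}$ and by $\psi(\tr{}^g\tilde\gamma X)$ on ${}^g\fl^j_{z,r}$. The annihilator of an intersection of lattices is the sum of the annihilators, so
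\[ (\gamma+\fl^j_{y,-r+})\cap{}^g(\tilde\gamma+\fl^j_{z,-r+})\ne\emptyset. \]
No element of the first set is small, so $\tilde\gamma\ne0$. By Lemma \ref{lm:good}(2) and (3), $\gamma$ and $\tilde\gamma$ are congruent up to $L^j(k)$-conjugacy. By Proposition \ref{prop:tree}(3) the ancestors of length $j+1$ coincide.

Now the remaining factors of $\theta$ are given by $\psi(\tr\gamma X)$ on the larger lattice $\fl^{j+1}_{y,r}\oplus\fn^{j+1}_{y,r/2+}$, and likewise for $\tilde\theta$ at $z$. Therefore
\[ (\gamma+\fl^{j+1}_{y,-r+}+\fn^{j+1}_{y,-r/2})\cap{}^g(\gamma+\fl^{j+1}_{z,-r+}+\fn^{j+1}_{z,-r/2})\ne\emptyset. \]
Lemma \ref{lm:good}(2) with $a=r/2$, followed by Lemma \ref{lm:good}(3), gives $g\in L^j_{y,r/2}\,L^{j+1}(k)\,L^j_{z,r/2}$. The outer factors lie in $H_y$ and $\tilde H_z$.
\end{proof}

\subsection{Comparison of the two fields}

\begin{theorem}\label{thm:cat}
Let $\Si\in\ST$. There are $\Lambda$-linear bijections
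\[ \Psi\colon e_y\CH e_z\longrightarrow e_y'\CH'e_z'\qquad(y,z\in\CA_\Si) \]
which are compatible with multiplication and send the elements $[v]$, $[\sa]$ and $e_ye_z$ to their counterparts for $k'$. Over $\BC$ they preserve the involution and, for $y=z$, the trace.
\end{theorem}
\begin{proof}
\emph{Step 1: intersections.} For $y,w\in\CA_\Si$ consider the group
\[ I_{y,w}=\{(c\,ge_y,\ c\,ge_w):\ c\in\Lambda^\times,\ g\in K_y\cap K_w\}\subseteq\CK_y^\times\times\CK_w^\times. \]
We claim that it corresponds to $I_{y,w}'$. Suppose that $l_1h_1=l_2h_2$ with $l_1\in L_y$, $h_1\in H_y$, $l_2\in L_w$ and $h_2\in H_w$. Then $l_1^{-1}l_2\in L_{y,0+}L_{w,0+}$ by Lemma \ref{lm:Lres}(3). It follows that
\[ K_y\cap K_w=(L_y\cap L_w)(H_y\cap H_w). \]
Up to a common scalar, the first factor contributes the pairs $([\sa_1],[\sa_2])$ with $(\sa_1,\sa_2)\in\sL((y,w),(y,w))$, by Lemma \ref{lm:Lres}(2). The second contributes the pairs $([v_1],[v_2])$ with $(v_1,v_2)$ in the image of $\fh_{y,0+}\cap\fh_{w,0+}$ in $\sV_y\times\sV_w$. In the $S$-weight $\beta$, this image is the first factor, the diagonal, or the second factor, according as $\beta(w-y)$ is positive, zero, or negative. This proves the claim.

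\emph{Step 2: one double coset.} The characters of $K_y^+$ and $K_w^+$ agree on the intersection, so $e_yge_w\ne0$ for all $g\in K_yK_w$. The module $\CK_y\otimes_{\Lambda[K_y\cap K_w]}\CK_w$ is a sum of cyclic modules indexed by $K_y^+\backslash K_yK_w/K_w^+$. Multiplication sends their generators to non-zero measures with disjoint supports. So it is an isomorphism onto $\CK_y\,e_ye_w\,\CK_w$. By Step 1, the rule $a\,e_ye_w\,b\mapsto a'\,e_y'e_w'\,b'$ is therefore a well-defined linear bijection.

\emph{Step 3: definition of $\Psi$.} By Proposition \ref{prop:int}, $e_y\CH e_z$ is supported on $K_yL(k)K_z$. By Lemma \ref{lm:Lres}(3), the $(K_y,K_z)$-double cosets in this set correspond to the $L_y$-orbits on $L(k)z$. Each orbit meets $\CA_\Si$. Hence
\begin{equation}\label{eq:bruhat}
e_y\CH e_z=\bigoplus_w\CK_y\,e_ye_w\,\CK_w\,[\ssb_w],
\end{equation}
where $w\in\CA_\Si$ runs over representatives of these orbits and $\ssb_w\in\sL(w,z)$. A point $w$ occurs if and only if $\sL(w,z)\ne\emptyset$. Two points $w,w_1$ are in the same orbit if and only if $\sL((y,w_1),(y,w))\ne\emptyset$. So the same $w$ and $\ssb_w$ serve for $k'$, and Step 2 gives a bijection $\Psi$ with
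\begin{equation}\label{eq:Psi}
\Psi(a\,e_ye_w\,b\,[\ssb])=a'\,e_y'e_w'\,b'\,[\ssb]'\qquad(a\in\CK_y,\ b\in\CK_w,\ \ssb\in\sL(w,z))
\end{equation}
for the chosen representatives $w$. By Lemma \ref{lm:Lres}(2), for both fields we have
\begin{equation}\label{eq:move}
[\sa_1]\,e_ye_w=e_{y_1}e_{w_1}[\sa_2]\qquad\text{for all }(\sa_1,\sa_2)\in\sL((y_1,w_1),(y,w)).
\end{equation}
Taking $y_1=y$, we see that \eqref{eq:Psi} holds for every $w\in\CA_\Si$.

\emph{Step 4: multiplicativity.} Call $f\in e_x\CH e_y$ \emph{compatible} if $\Psi(fh)=\Psi(f)\Psi(h)$ for all $z$ and all $h\in e_y\CH e_z$. Products and linear combinations of compatible elements are compatible. By \eqref{eq:bruhat} it suffices to treat three kinds of elements.

Elements of $\CK_y$ are compatible by \eqref{eq:Psi}.

Next let $\sa\in\sL(x,y)$. Some $n\in N_L(S)(k)$ maps $y$ to $x$, and $[\sa]\in\CK_x[\res_{x,y}n]$. So we may assume that $\sa=\res_{x,y}n$. As $n$ preserves $\CA_\Si$, the relation \eqref{eq:move} applies for every $w$, with $\sa_1=\sa$ and $w_1=nw$. Together with \eqref{eq:rels} and \eqref{eq:Psi}, this shows that $[\sa]$ is compatible.

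It remains to treat the products $e_ye_w$. First let $y_1$ be near $y$. Then $L_{y_1}\subseteq L_y$, and by \eqref{eq:prod}
\[ K_y^+\subseteq K_{y_1}^+\subseteq K_{y_1}\subseteq K_y. \]
So $e_ye_{y_1}=e_{y_1}e_y=e_{y_1}$ and $\CK_{y_1}\subseteq\CK_y$. This inclusion is determined by $I_{y,y_1}$. Indeed, $e_{y_1}$ is the average of all $a$ with $(a,e_{y_1})\in I_{y,y_1}$, and $b=ae_{y_1}$ for every $(a,b)\in I_{y,y_1}$. By Step 1 it is the same inclusion for both fields. By \eqref{eq:Psi}, the map $\Psi$ for $(y_1,z)$ is then the restriction of the map $\Psi$ for $(y,z)$. Since $e_{y_1}\in\CK_y$, it follows that $e_ye_{y_1}$ and $e_{y_1}e_y$ are compatible.

Finally, let $z$ lie on the segment from $y$ to $w$. Decomposing into $S$-weights and using \eqref{eq:prod}, we get $K_z^+=(K_z^+\cap K_y^+)(K_z^+\cap K_w^+)$. Hence
\begin{equation}\label{eq:convex}
e_ye_ze_w=e_ye_w.
\end{equation}
By compactness we can subdivide the segment so that, of any two consecutive points, one is near the other. By \eqref{eq:convex}, $e_ye_w$ is a product of compatible elements.

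\emph{Step 5: involution and trace.} We have $[v]^*=[-v]$, $[\sa]^*=[\sa^{-1}]$ and $(e_ye_w)^*=e_we_y$, so $\Psi$ preserves the involution. For $y=z$ the trace vanishes on the summands of \eqref{eq:bruhat} with $w\ne y$, and on all basis vectors of $\CK_y$ other than $e_y$. Its value on $e_y$ is $\vol(K_y^+)^{-1}$. This is the same for both fields, because $\vol(G_{y,0+})$ is, and the index of $K_y^+$ in $G_{y,0+}$ is $\prod_i\prod_{0<a\le r_i/2}|\sn^i_{y,a}|$.
\end{proof}

\section{Decomposition of Moy--Prasad inductions}\label{sec:dec}

\subsection{Triples}
A \emph{triple} for $\Si\in\ST$ is $\tau=(y,s,\sX)$, where $y\in\CA_\Si$, $s$ is a real number with $0<s\le r_d$, and $\sX\in\ssl_{y,-s}$. If $s=r_d$ we require $\sX$ to be nilpotent. On $H_{y,s}$ define
\[ \chi_\sX(\ve(Y))=\psi\big(\tr(\sX\res_y^sY^d)\big),\qquad\xi_\tau=\theta\chi_\sX. \]
By \eqref{eq:bch2}, the function $\xi_\tau$ satisfies \eqref{eq:theta}, except that for $s=r_d$ the element $\Gamma_d$ in $\omega$ is replaced by $\Gamma_d+\sX$. The form remains non-degenerate, since $\sX$ is then nilpotent and commutes with $\Gamma_d$. So $\xi_\tau$ restricts to an $H_{y,s}$-invariant character of $H_{y,s}^+$. There is a unique irreducible representation $\eta_\tau$ of $H_{y,s}$ above this character, and its dimension is $|\sV_y|^{1/2}$. Put
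\[ Q(\tau)=\ind_{H_{y,s}}^{G(k)}\eta_\tau. \]
For the root of $\ST$ this is $\ind_{G_{y,s}}^{G(k)}\chi_\sX$. Let $n(\tau)$ be the largest power of $p$ dividing the size of the $\sL_y(\BF_q)$-orbit of $\sX$.

We consider formal sums of triples with non-negative integer coefficients. The triples may belong to different data. We write $\sim$ between two such sums if the corresponding direct sums of the $Q(\tau)$ are isomorphic, and likewise those of the $Q'(\tau)$.

\subsection{Relations}
Conjugation by $L(k)$ and Lemma \ref{lm:Lres}(2) give
\begin{equation}\label{eq:conj}
(y,s,\sX)\sim(z,s,{}^\sa\sX)\qquad\text{for }\sa\in\sL(z,y).
\end{equation}
These two triples have the same $n(\tau)$, because $\sa$ conjugates $\sL_y$ to $\sL_z$.

Let $(y_1,s_1)$ be near $(y,s)$ in $\CA_\Si\times\BR$. Decompose $\ssl_{y,-s}=\ssl_<\oplus\ssl_=\oplus\ssl_>$ according to the sign of $\beta(y_1-y)+s_1-s$, where $\beta$ is the $S$-weight. Then $\ssl_{y_1,-s_1}=\ssl_=$.

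\begin{lemma}\label{lm:wall}
Suppose that $\tau_1=(y_1,s_1,\sX)$ and all $\tau_\sY=(y,s,\sX+\sY)$, for $\sY\in\ssl_>$, are triples. Then $\tau_1\sim\sum_{\sY\in\ssl_>}\tau_\sY$.
\end{lemma}
\begin{proof}
Put $H=H_{y,s}$, $H^+=H^+_{y,s}$ and $H_1=H_{y_1,s_1}$. As the two points are near, we have $H_1\subseteq H$ and $\fl_{y,s+}\subseteq\fl_{y_1,s_1}\subseteq\fl_{y,s}$. Moreover,
\[ H_1\cap H^+=\ve\Big(\fl_{y_1,s_1}\oplus\bigoplus_i\fn^i_{y,r_i/2+}\Big)\subseteq H^+_{y_1,s_1}. \]
The annihilator of $\fl_{y_1,s_1}/\fl_{y,s+}$ in $\ssl_{y,-s}$ is $\ssl_>$. So the extensions of $\xi_{\tau_1}$ from $H_1\cap H^+$ to $H^+$ are the characters $\xi_{\tau_\sY}$, and their number equals the index. They are all $H$-invariant. By Mackey's formula, the restriction of $\ind_{H_1}^H\eta_{\tau_1}$ to $H^+$ is the sum of these characters, each with multiplicity $[H:H_1H^+]\,|\sV_{y_1}|^{1/2}$.

Write $\sV_y=\sV_<\oplus\sV_=\oplus\sV_>$ according to the sign of $\beta(y_1-y)$. Then $\sV_{y_1}=\sV_=$ and $[H:H_1H^+]=|\sV_<|$. Also $|\sV_<|=|\sV_>|$, as $\omega$ is $S$-invariant. So the multiplicity is $|\sV_y|^{1/2}$, and $\ind_{H_1}^H\eta_{\tau_1}\cong\bigoplus_\sY\eta_{\tau_\sY}$.
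\end{proof}

\begin{lemma}\label{lm:descent}
Let $\tilde\Si$ be a child of $\Si$ with last term $(r,\Gamma)$, and let $\tilde\tau=(y,r,\sX)$ be a triple for $\tilde\Si$. Then the triple $\tau=(y,r,\Gamma+\sX)$ for $\Si$ satisfies $\tau\sim c\,\tilde\tau$, where $c$ is the integer
\[ c=|\sn^{d+1}_{y,r/2}|^{1/2}\prod_{r/2<b<r}|\sn^{d+1}_{y,b}|. \]
\end{lemma}
\begin{proof}
Write $\fm=\fl^{d+1}$, $\fn=\fn^{d+1}$ and $\sn=\sn^{d+1}$. Choose $Z\in\fm_{y,-r}$ with residue $\Gamma+\sX$, and put $\psi_Z(\ve(Y))=\psi(\tr ZY)$. By \eqref{eq:bch2}, the map $\ve(Y)\mapsto Y^d$ is a homomorphism $H_{y,r/2+}\to\fl_{y,r/2+}/\fl_{y,r+}$, so $\psi_Z$ is a character of $H_{y,r/2+}$. For $r/2<b\le r$, and also for $b=r/2+$, let $B_b$ be the preimage of $\fm_{y,r}+\fn_{y,b}$. Let $\eta$ be the irreducible representation of $H_y$ above $\theta$, and put $\eta_b=\eta|_{B_b}\otimes\psi_Z$. Then $B_r=H_{y,r}$ and $\eta_r=\eta_\tau$.

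Let $r/2<b<r$. We have $\ind_{B_{b+}}^{B_b}\eta_{b+}=\bigoplus_\zeta\eta_b\otimes\zeta$, where $\zeta$ runs over the characters of $B_b/B_{b+}=\sn_{y,b}$. For $A\in\fn_{y,r-b}$, the element $\ve(A)\in L_{y,0+}$ normalizes $B_b$ and fixes the class of $\eta$. It changes $\psi_Z$ by the character $\ve(Y)\mapsto\psi(\tr[A,Z]Y)$. Every $\zeta$ arises in this way, because $\ad(\Gamma+\sX)$ maps $\sn_{y,r-b}$ onto $\sn_{y,-b}$. Hence
\[ \ind_{B_{b+}}^{G(k)}\eta_{b+}\cong\big(\ind_{B_b}^{G(k)}\eta_b\big)^{\oplus|\sn_{y,b}|}. \]
Finally, $\tilde H^+_{y,r}\subseteq B_{r/2+}\subseteq\tilde H_{y,r}$, and $\tilde H^+_{y,r}$ acts on $\eta_{r/2+}$ by $\theta\psi_Z=\xi_{\tilde\tau}$. Counting dimensions, the induction of $\eta_{r/2+}$ to $\tilde H_{y,r}$ is a sum of $|\sn_{y,r/2}|^{1/2}$ copies of $\eta_{\tilde\tau}$.
\end{proof}

\subsection{Terminal triples}
Call a triple $\tau$ for $\Si$ \emph{terminal} if there are $y\in\CA_\Si$ and a self-adjoint idempotent $f\in\CK_y$ with $Q(\tau)\cong\CH f$ and $Q'(\tau)\cong\CH'f'$.

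\begin{lemma}\label{lm:terminal}
If $(y_1,s_1)$ is near $(y,0)$, then every triple $\tau=(y_1,s_1,\sX)$ is terminal.
\end{lemma}
\begin{proof}
Decompose $\sV_y$ as in the proof of Lemma \ref{lm:wall}, and choose a Lagrangian subspace $\mathsf W$ of $\sV_{y_1}=\sV_=$. On the preimage $J\subseteq H_{y_1,s_1}$ of $\mathsf W$, the function $\xi_\tau$ is a character, and it induces $\eta_\tau$. So $Q(\tau)\cong\CH f$, where $f$ is the idempotent of this character.

We have $K_y^+\subseteq J\subseteq K_y$. The group $J$ is the product of $L_{y_1,s_1}$ and the preimage of $\mathsf W\oplus\sV_>$ in $H_y$, and $\chi_\sX$ is trivial on the second factor. Looking at matrix entries, we see that $L_{y_1,s_1}$ is the preimage in $L_y$ of
\[ \mathsf J=\{\sa\in\sL(y,y):\ \text{all $T$-weights $\beta$ occurring in $\sa-1$ satisfy }\beta(y_1-y)\ge s_1\}. \]
On this factor, $\chi_\sX$ takes the value $\psi(\tr\sX(\sa-1))$ at an element with residue $\sa$. Therefore $f$ is the average of
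\[ \psi(\tr\sX(\sa-1))^{-1}\,[\sa][v]\qquad\text{over }\sa\in\mathsf J,\ v\in\mathsf W\oplus\sV_>. \]
This element lies in $\CK_y$, and the formula is the same for $k'$.
\end{proof}

\subsection{The recursion}

\begin{theorem}\label{thm:dec}
For every triple $\tau$ there are terminal triples $\tau_1,\dots,\tau_m$ such that
\[ n(\tau)\,\tau\sim\tau_1+\dots+\tau_m. \]
\end{theorem}
\begin{proof}
Write $\langle\tau\rangle=n(\tau)\,\tau$. We first establish three moves.

(i) \emph{Let $\tau=(y,s,\sX)$ with $\sX$ nilpotent. Then $\langle\tau\rangle\sim\langle\tau_1\rangle$ for a triple $\tau_1=(y_1,s_1,\sX_1)$ for the same datum, with $s_1<s$.}

By \eqref{eq:conj} we may assume that $\mu$ is as in Lemma \ref{lm:nilp}. Take $\tau_1=(y+\delta\mu,\,s-2\delta,\,\sX)$ with $\delta>0$ small. Then $\ssl_>=\ssl_{y,-s}(>2)$, and all elements of $\sX+\ssl_>$ are conjugate to $\sX$. So $\tau_1\sim|\ssl_>|\,\tau$ by Lemma \ref{lm:wall}. The group $\sL_{y_1}$ is the Levi factor of $\sP$. By Lemma \ref{lm:nilp},
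\[ |\sL_y(\BF_q)\,\sX|=[\sL_y(\BF_q):\sP(\BF_q)]\cdot|\sL_{y_1}(\BF_q)\,\sX|\cdot|\ssl_>|. \]
The index is prime to $p$, so $n(\tau)=|\ssl_>|\,n(\tau_1)$. This proves (i).

(ii) \emph{Let $\tau=(y,s,\sX)$ with $\sX$ not nilpotent. Then $\langle\tau\rangle$ is equivalent to an integer multiple of $\langle\tilde\tau\rangle$, where $\tilde\tau$ is a triple for a child of $\Si$, with the same $s$ and a nilpotent element.}

Write $\sX=\Gamma+\sX_0$ for the Jordan decomposition. By Proposition \ref{prop:tree}(2) and \eqref{eq:conj}, we may assume that $(s,\Gamma)$ is the last term of a child $\tilde\Si$ with $y\in\CA_{\tilde\Si}$. By Lemma \ref{lm:descent}, $\tau\sim c\,\tilde\tau$ with $\tilde\tau=(y,s,\sX_0)$. Let $\mathsf Z$ be the stabilizer of $\Gamma$ in $\sL_y(\BF_q)$. The size of the orbit of $\sX$ is divisible by $|\mathsf Z\,\sX_0|$. As $\tilde\sL_y(\BF_q)$ is normal in $\mathsf Z$, this is divisible by $|\tilde\sL_y(\BF_q)\,\sX_0|$. So $n(\tilde\tau)$ divides $n(\tau)$, which proves (ii).

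(iii) \emph{Let $0<s<r_d$, and let $\tau_1=(y_1,s_1,\sX)$ be a triple with $(y_1,s_1)$ near $(y,s)$. Then $\langle\tau_1\rangle$ is equivalent to a sum of terms $\langle\tau\rangle$, where the triples $\tau$ have first entries $(y,s)$.}

Let $\Omega$ be an $\sL_y(\BF_q)$-orbit in $\ssl_{y,-s}$. By Lemma \ref{lm:wall} and \eqref{eq:conj}, we must show that the $p$-part $|\Omega|_p$ divides $n(\tau_1)\,|(\sX+\ssl_>)\cap\Omega|$. Let $\sP\subseteq\sL_y$ be the parabolic subgroup defined by $y_1-y$. Its Levi factor is $\sL_{y_1}$. The set
\[ (\sL_{y_1}(\BF_q)\,\sX+\ssl_>)\cap\Omega \]
has $|\sL_{y_1}(\BF_q)\,\sX|\cdot|(\sX+\ssl_>)\cap\Omega|$ elements. It is stable under $\sP(\BF_q)$, which contains a Sylow $p$-subgroup of $\sL_y(\BF_q)$. Every orbit of a Sylow $p$-subgroup on $\Omega$ has size divisible by $|\Omega|_p$. This proves (iii).

We now combine the moves. Divide $\CA_\Si\times\BR$ into cells by the hyperplanes $\alpha(y)=j$ and $\alpha(y)+s=j$, where $j\in\BZ$ and $\alpha$ is zero or a root of $G$. Equations which do not define a hyperplane are discarded. On each cell, $\sL_y$ and $\ssl_{y,-s}$ are constant. The arrangement is locally finite and periodic under $X_*(S)\times\BZ$, so the infima of $s$ on the cells form a closed discrete subset of $\BR$. For a triple $\tau=(y,s,\sX)$, let $s_0(\tau)\ge0$ be the infimum on the cell of $(y,s)$. It is attained at a point $(y_0,s_0)$ of the closure of that cell.

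By (i) we may assume that $s<r_d$. Move $(y,s)$ along the segment towards $(y_0,s_0)$, keeping $\sX$ fixed. Inside the cell, Lemma \ref{lm:wall} applies with $\ssl_>=0$, and $n(\tau)$ is constant. So the class of $\langle\tau\rangle$ is locally constant, and we may assume that $(y,s)$ is near $(y_0,s_0)$. If $s_0=0$, then $\tau$ is terminal by Lemma \ref{lm:terminal}.

If $s_0>0$, apply (iii). Then apply (ii) to each resulting triple whose element is not nilpotent, and finally apply (i) to all the triples obtained. This replaces $\langle\tau\rangle$ by a finite sum of terms $\langle\tau_1\rangle$ with $s_0(\tau_1)<s_0(\tau)$, each for $\Si$ or for a child of $\Si$.

We repeat this procedure. In passing to a child, either $\dim L$ drops, or $L$ and hence $\CA_\Si$ and its cells are unchanged. So along any branch of the recursion $\dim L$ drops finitely often, and in between $s_0$ decreases strictly within a fixed closed discrete subset of $\BR_{\ge0}$. Every branch is therefore finite. Since each step produces finitely many terms, the procedure ends.
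\end{proof}

\begin{remark}\label{rem:unitary}
Over $\BC$, each $Q(\tau)$ has a natural invariant inner product. Every isomorphism in this section is composed of conjugations, induction in stages, and isomorphisms between finite-dimensional unitary representations of compact groups. The latter can be chosen isometric. So over $\BC$ the isomorphisms in Lemma \ref{lm:terminal} and Theorem \ref{thm:dec} can be chosen isometric.
\end{remark}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:equiv}}
For the triple $\tau=(x,s,0)$ at the root of $\ST$ we have $n(\tau)=1$ and $Q(\tau)=\CH e_{G_{x,s}}$. These modules generate $\Rep_\Lambda G(k)$. By Theorem \ref{thm:dec}, the modules $\CH e_{\Si,y}$, for $\Si\in\ST$ and $y\in\CA_\Si$, therefore form a family of finitely generated projective generators. By Proposition \ref{prop:int} and Theorem \ref{thm:cat}, the full subcategories which they form for $k$ and $k'$ are isomorphic.

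By Morita theory this isomorphism extends to an equivalence $\Psi$ over $\Lambda$. It satisfies $e_y'\Psi(V)=e_yV$, compatibly with the maps of Theorem \ref{thm:cat}. For every $\CK_y$-module $\rho$, regarded also as a $\CK_y'$-module, we have $\ind_{K_y}^{G(k)}\rho=\CH e_y\otimes_{\CK_y}\rho$. Hence
\begin{equation}\label{eq:cind}
\Psi\big(\ind_{K_y}^{G(k)}\rho\big)\cong\ind_{K_y'}^{G(k')}\rho,
\end{equation}
which is (3). A representation over $R$ is a representation over $\Lambda$ with a commuting action of $R$. So $\Psi$ induces equivalences over all $R$, compatible with extension of scalars.

For a terminal triple, \eqref{eq:cind} gives $\Psi(Q(\tau))\cong Q'(\tau)$. Let $\Omega\subseteq\sg_{x,-s}$ be stable under $\sG_x(\BF_q)$. By \eqref{eq:conj}, the sum $\sum_{\sX\in\Omega}(x,s,\sX)$ is equivalent to a sum of terms $n(\tau)\,\tau$. By Theorem \ref{thm:dec} it is equivalent to a sum of terminal triples. Therefore
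\[ \Psi\Big(\bigoplus_{\sX\in\Omega}Q(x,s,\sX)\Big)\cong\bigoplus_{\sX\in\Omega}Q'(x,s,\sX). \]
These direct sums represent the functors $V\mapsto V^\Omega$ for the two fields. This proves (1).

For (2), note that $\CH=\sum_{\Si,y}\CH e_{\Si,y}\CH$. So each $e_K$ is a finite sum of terms $h\,e_yg$ with $h\in\CH$ and $g\in G(k)$, and each vector of $V$ is a finite sum of translates of vectors in the spaces $e_zV$. Thus $V$ is cuspidal if and only if the functions $g\mapsto e_ygv$, for $v\in e_zV$, have compact support modulo the center. By Proposition \ref{prop:int} we may take $y$ and $z$ for the same datum. The condition then says that the summand of \eqref{eq:bruhat} indexed by $w$ kills $v$, for all $w$ outside a subset of $\CA$ which is bounded modulo the central directions. This condition is preserved by $\Psi$. \qed

\subsection{Proof of Theorem \ref{thm:hecke}}
Let $s_1<s_2<\cdots$ be the positive jumps of the filtration at $x$. Put $\epsilon_0=e_{G_{x,0+}}$ and $\epsilon_j=e_{G_{x,s_j+}}-e_{G_{x,s_j}}$. These are orthogonal idempotents, and
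\[ \CH=\bigoplus_{i,j}\epsilon_i\CH\epsilon_j,\qquad e_{G_{x,r}}=\epsilon_0+\sum_{s_j<r}\epsilon_j. \]
The idempotent $\epsilon_0$ is $e_x$ for the root of $\ST$. For $j\ge1$ we have $\CH\epsilon_j\cong\bigoplus_{\sX\ne0}Q(x,s_j,\sX)$. As in the previous proof, for each $j$ there are a finite set $A_j$ and self-adjoint idempotents $f_\alpha$, $\alpha\in A_j$, each lying in some $\CK_y$, such that
\[ \CH\epsilon_j\cong\bigoplus_{\alpha\in A_j}\CH f_\alpha,\qquad\CH'\epsilon_j'\cong\bigoplus_{\alpha\in A_j}\CH'f_\alpha'. \]
The first isomorphism is given by elements $u_\alpha\in\epsilon_j\CH f_\alpha$ and $w_\alpha\in f_\alpha\CH\epsilon_j$ with $\sum_{\alpha\in A_j}u_\alpha w_\alpha=\epsilon_j$ and $w_\alpha u_\beta=\delta_{\alpha\beta}f_\alpha$. The second is given by elements $u'_\alpha,w'_\alpha$ in the same way. Define
\[ \iota(h)=\sum_{\alpha,\beta\in\bigsqcup_jA_j}u'_\alpha\,\Psi(w_\alpha hu_\beta)\,w'_\beta. \]
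The sum is finite. Terms in which $f_\alpha$ and $f_\beta$ belong to different data vanish by Proposition \ref{prop:int}. By Theorem \ref{thm:cat}, $\iota$ is an algebra homomorphism with $\iota(\epsilon_j)=\epsilon_j'$, and exchanging the roles of $k$ and $k'$ gives its inverse. This proves the first assertion. The second follows by cutting with $e_{G_{x,r}}$ and extending scalars.

Over $\BC$, Remark \ref{rem:unitary} allows us to take $w_\alpha=u_\alpha^*$ and $w'_\alpha=u_\alpha'^*$. Then $\iota$ preserves the involution, because $\Psi$ does. The trace $t$ satisfies $t(h)=\sum_\alpha t(w_\alpha hu_\alpha)$, and similarly for $k'$. So $\iota$ preserves the trace as well. \qed

\subsection{Proofs of the corollaries}
Every algebraically closed field of characteristic $\ne p$ is a $\Lambda$-algebra, and so is $\overline\BZ_\ell$. Conjugate characters of $G_{x,s}$ have the same multiplicity in any representation, and the depth of $V$ is the infimum of the $s$ with $V^{G_{x,s}}\ne0$ for some $x\in\CA$. So the first assertion of Corollary \ref{cor:mod} follows from Theorem \ref{thm:equiv}. The second follows because $\Psi$ over $\overline\BZ_\ell$ preserves admissible lattices, by Theorem \ref{thm:equiv}(1), and commutes with extension of scalars.

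The full $C^*$-algebra of $G(k)$ is the enveloping $C^*$-algebra of $\CH\otimes_\Lambda\BC$, and its spectrum is the unitary dual. The reduced $C^*$-algebra is the completion in the representation defined by the trace, and the Plancherel measure is determined by the trace. For semisimple $G$ the discrete series are the atoms of this measure, and their masses are the formal degrees. All of this is preserved by the complex isomorphism $\iota$. By construction, the equivalence of module categories induced by $\iota$ is isomorphic to $\Psi$. This proves Corollary \ref{cor:cstar}. \qed

\end{document}
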